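\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbb{H}}
\DeclareMathOperator{\supp}{supp}

\title{A characterization of Choquet--Deny monoids and actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Choquet--Deny theorem says that bounded harmonic functions on an abelian group are constant, for every non-degenerate random walk. The countable groups with this property are known to be the FC-hypercentral ones.
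We solve the corresponding problem for all countable monoids and semigroups, and for all their actions on countable sets, including the Schreier graphs of groups.
In particular,
\begin{itemize}
 \item a monoid is Choquet--Deny if and only if it satisfies a strong form of Ore's condition and its largest right cancellative quotient embeds in an FC-hypercentral group;
 \item every metrizable minimal proximal flow is a boundary of some random walk, which gives a direct link between strong amenability and the Choquet--Deny property;
 \item Choquet--Deny Schreier graphs can have exponential growth, and already for the lamplighter group they form a non-Borel set.
\end{itemize}
The proofs rest on a combinatorial description of the sets in which a random walk can remain forever.
\end{abstract}

\tableofcontents

\section{Introduction}

A random walk is \emph{Liouville} if all its bounded harmonic functions are constant. Blackwell~\cite{blackwell} and Choquet and Deny~\cite{cd} discovered that on an abelian group every non-degenerate random walk is Liouville. Their theorem raises the problem of determining all the structures on which the Liouville property is automatic. These are called \emph{Choquet--Deny}.

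For countable groups the problem is settled. Dynkin and Malyutov~\cite{dm} treated nilpotent groups, and Jaworski~\cite{jaworski} all FC-hypercentral groups. Frisch, Hartman, Tamuz and Vahidi Ferdowsi~\cite{fhtv} proved that there are no further examples. Since then the property has been studied for discrete measured groupoids~\cite{groupoids} and characterized for connected Lie groups~\cite{bf}.

For semigroups much less is known. The Choquet--Deny theorem holds in the commutative case~\cite{lauzeng}, and Chu and Li~\cite[Section~7]{chuli} extended it to semigroups with a central series. The situation is similar for the action of a group on the cosets of a subgroup. Several works ask whether \emph{some} random walk on a given Schreier graph is Liouville~\cite{jz,st}, or treat particular graphs~\cite{kaimanovich}. To our knowledge, no necessary and sufficient condition for \emph{all} walks to be Liouville was known in either setting. The answer for groups is phrased in terms of conjugacy classes and normal subgroups, which are no longer available here.

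This paper gives such a condition, for an arbitrary action of a countable monoid $S$. Call a set $P\subseteq S$ containing the identity \emph{hyperthick} if for all finite $A\subseteq P$ and $F\subseteq S$ there is $g\in S$ with $AgF\subseteq P$. We show that a set can trap some random walk forever exactly when it contains a hyperthick set. As a consequence, an action is Choquet--Deny exactly when $xP$ meets $yP$ for all points $x,y$ and all hyperthick $P$.

For a monoid acting on itself this leads to a structure theorem. A monoid is Choquet--Deny if and only if every hyperthick set meets every right ideal, and the largest right cancellative quotient embeds in an FC-hypercentral group. An entropy argument shows that the Choquet--Deny property forces this quotient to be cancellative on the left as well. For right cancellative monoids and for monoids of matrices, hyperthick sets can be eliminated from the answer.

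The method also bears on a question raised in the introduction of~\cite{fhtv}. The strongly amenable countable groups are again the FC-hypercentral ones~\cite{ftv}. The two classifications have different proofs, and the authors ask whether the two properties are connected in a deeper way. We show that every metrizable minimal proximal flow is itself a boundary of a random walk. This explains why Choquet--Deny implies strongly amenable, with no reference to conjugacy classes. We give no new proof of the converse for groups, and we show that the converse fails for monoids.

All our random walks are built with the technique of records of a heavy-tailed distribution. It was introduced in this context in~\cite{fhtv}, and developed by Erschler and Kaimanovich~\cite{ek} and by Chawla and Frisch~\cite{cf}. The new point is that the combinatorial input this technique needs is also \emph{necessary}: it can be extracted from any non-constant bounded harmonic function by a zero-one law.

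\paragraph{Outline.}
Section~\ref{background} collects known material on random walks, semigroups and records, with short proofs where the usual statements are given only for groups.

The classification is in Section~\ref{classification}. We relate hyperthick sets to random walks in Section~\ref{thicksec}, and characterize Choquet--Deny actions in Section~\ref{actionsec} (Theorem~\ref{actions}). Section~\ref{cancelsec} deals with cancellativity. The structure theorem for monoids (Theorem~\ref{main}) is in Section~\ref{mainsec}, with its special cases.

Section~\ref{applications} treats proximal flows and Schreier graphs. In Appendix~\ref{complexity} we show that no Borel condition can replace our criterion for actions.

\section{Background}\label{background}

All monoids and groups in this paper are countable, and ideals are nonempty.

\subsection{Random walks and monoid actions}

Let $S$ be a monoid, with identity $1$, acting on the right on a countable set $X$. A probability measure $\mu$ on $S$ is \emph{non-degenerate} if its support generates $S$ as a monoid. The corresponding random walk is
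\[
 w_0=1,\qquad w_t=\xi_1\cdots\xi_t ,
\]
where the steps $\xi_i$ are independent with law $\mu$. We write $\mu^t$ for the law of $w_t$. A bounded function $h:X\to\R$ is \emph{harmonic} if
\[
 h(x)=\sum_{s\in S}\mu(s)\,h(xs)\qquad\text{for all }x\in X .
\]

\begin{definition}
The measure $\mu$ is \emph{Liouville} on $X$ if every bounded harmonic function is constant. The action is \emph{Choquet--Deny} if every non-degenerate measure is Liouville on $X$. The monoid $S$ is \emph{Choquet--Deny} if its action on itself by right multiplication is.
\end{definition}

Semigroups are covered by adjoining a new identity. Indeed, harmonic functions extend uniquely to the new element, and mixing $\mu$ with the point mass at $1$ does not change them. If $H$ is a subgroup of a group $G$, the harmonic functions on $H\backslash G$ are the $H$-invariant harmonic functions on $G$. So $H\backslash G$ is Choquet--Deny exactly when $H$ acts ergodically on the Poisson boundary of every non-degenerate measure on $G$.

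We need two classical facts. For the history of the first, see~\cite[Section~3]{bf}.

\begin{lemma}\label{limits}
Let $\mu$ be non-degenerate, $h$ bounded and harmonic, and $x\in X$. There is a random variable $\hat h(x)$ with mean $h(x)$ such that almost surely $h(xw_ts)\to\hat h(x)$ for every $s\in S$.
\end{lemma}

\begin{proof}
Let $\hat h(x)$ be the limit of the bounded martingale $M_t=h(xw_t)$. Given $s$, choose $k$ with $\mu^k(s)>0$. Then
\[
 \mu^k(s)\sum_t\E\big(h(xw_ts)-M_t\big)^2\le\sum_t\E(M_{t+k}-M_t)^2
 =\sum_t\big(\E M_{t+k}^2-\E M_t^2\big).
\]
The last sum is at most $k\|h\|_\infty^2$, so $h(xw_ts)-M_t\to0$ almost surely.
\end{proof}

\begin{lemma}\label{merge}
If $\mu(1)>0$ and $\mu$ is Liouville on $S$, then for every $s\in S$ the total variation distance between the laws of $sw_t$ and $w_t$ tends to zero.
\end{lemma}

\begin{proof}
Write $\mu=c\delta_1+(1-c)\mu'$ with $0<c<1$. Comparing binomial distributions gives $\|\mu^{t+1}-\mu^t\|_1\to0$. If the claim fails, there are $\delta>0$ and functions $\phi_t:S\to[0,1]$ with $\E\phi_t(sw_t)-\E\phi_t(w_t)\ge\delta$ along a subsequence. Along a further subsequence the functions $x\mapsto\E\phi_t(xw_t)$ converge pointwise. The limit $h$ is harmonic by dominated convergence and the first observation, and $h(s)-h(1)\ge\delta$, a contradiction.
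\end{proof}

\subsection{Basic concepts of semigroup and group theory}\label{algebra}

A monoid $S$ is \emph{left reversible} if $xS\cap yS\ne\varnothing$ for all $x,y\in S$. This is Ore's condition. In such a monoid, put
\[
 x\sim y\quad\Longleftrightarrow\quad xs=ys\text{ for some }s\in S .
\]
The set $\{s:xs=ys\}$ is empty or a right ideal, and any two right ideals meet. It follows that $\sim$ is a congruence, and $S/{\sim}$ is the largest right cancellative quotient of $S$ (see~\cite{gk}).

By Ore's theorem~\cite[Section~1.10]{cp}, a cancellative left reversible monoid $T$ embeds in a group. If it generates the group $G$, then $G=TT^{-1}$. Taking common denominators, we see that
\begin{equation}\label{ore}
 \text{for every finite }K\subseteq G\text{ there is }u\in T\text{ with }Ku\subseteq T .
\end{equation}

A nontrivial group is \emph{ICC} if all its nontrivial conjugacy classes are infinite. A group is \emph{FC-hypercentral} if it has no ICC quotient. This property passes to subgroups, and a finitely generated group has it if and only if it is virtually nilpotent~\cite{duguid,mclain}. We will also use Neumann's lemma~\cite{neumann}: no group is a finite union of cosets of subgroups of infinite index.

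\subsection{Random walks governed by records}\label{recordsec}

The following is a version of the construction of~\cite{fhtv,ek}. Fix an integer $r\ge7$ and list the elements of $S$ as $(s_n)_{n\ge r}$, possibly with repetitions. Let $(g_n)_{n\ge r}$ be any sequence in $S$. Denote by $Q_n$ the set of products of at most $n^2$ factors from $\{s_m,g_m:r\le m<n\}$, including the empty product. The set $Q_n$ is finite and depends only on the $g_m$ with $m<n$. So we are free to choose each $g_n$ in terms of $Q_n$.

To sample one step, first draw a \emph{level} $\ell$ with
\[
 \Prob(\ell\ge n)=r/n\qquad(n\ge r).
\]
Given $\ell=n$, the step is \emph{exceptional} and equal to $s_n$ with probability $1/n$. Otherwise it equals $g_n$. The law $\mu$ of the step has full support. It has finite Shannon entropy, because $\ell$ does.

For groups there is a symmetric variant. We invert each step with probability $1/2$, and allow inverses among the factors defining $Q_n$.

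Let $1=\tau_1<\tau_2<\cdots$ be the times at which the level exceeds all previous levels, and let $n_1<n_2<\cdots$ be the levels at these times. Call $k$ \emph{good} if $\xi_{\tau_k}=g_{n_k}$ (or $g_{n_k}^{\pm1}$ in the symmetric variant), and
\[
 w_{\tau_k-1}\in Q_{n_k},\qquad
 \xi_{\tau_k+1}\cdots\xi_t\in Q_{n_k}\quad\text{for }\tau_k\le t<\tau_{k+1}.
\]

\begin{lemma}\label{records}
Conditionally on any value of $n_1$, the expected number of indices $k$ which are not good is at most $6/r$.
\end{lemma}

\begin{proof}
Condition on $n_1=m$. For $n\ge m$ let $\theta<\theta'$ be the first two times at which the level is at least $n$. The pair $(\theta,\theta')$, the draw made at time $\theta$ and the draw made at time $\theta'$ are independent. The number $n$ is one of the $n_k$ exactly when the level at time $\theta$ is $n$. This has probability $1$ if $n=m$, and $1/(n+1)$ if $n>m$.

Suppose that $n=n_k$. Then $k$ is good unless the step at time $\theta$ is exceptional, or the level at time $\theta'$ is $n$, or $\theta'>n^2$. Each of these three events has conditional probability at most $1/n$. For the last one, this follows from $\E\theta'\le1+2n/r\le n$ and Markov's inequality. The expectation is therefore at most
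\[
 \frac3m+\sum_{n>m}\frac{3}{n(n+1)}\le\frac6r. \qedhere
\]
\end{proof}

\section{The Choquet--Deny property for monoids}\label{classification}

We first describe where a random walk can be trapped. This settles the case of general actions, and we then use the multiplication on both sides to analyze monoids.

\subsection{Hyperthick sets}\label{thicksec}

A subset of $S$ is \emph{thick} if it contains a translate $gF$ of every finite set $F$. We ask that one translate can be appended to any finitely many elements of the set at once.

\begin{definition}
A set $P\subseteq S$ is \emph{hyperthick} if $1\in P$ and, for all finite $A\subseteq P$ and $F\subseteq S$, there is $g\in S$ with $AgF\subseteq P$. If $S$ is a group and one can always achieve $AgF\cup Ag^{-1}F\subseteq P$, we call $P$ \emph{symmetrically hyperthick}.
\end{definition}

The basic examples are a variant of the finite product sets of Ramsey theory~\cite{hs}. Fix finite sets $F_1\subseteq F_2\subseteq\cdots$ with union $S$. For a sequence $(g_n)$ in $S$ put
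\begin{equation}\label{recursion}
 P_0=\{1\},\qquad P_n=P_{n-1}\cup P_{n-1}g_nF_n .
\end{equation}
The union of these sets is
\begin{equation}\label{products}
 \{g_{n_1}f_1\cdots g_{n_k}f_k : k\ge0,\ n_1<\dots<n_k,\ f_i\in F_{n_i}\}.
\end{equation}
It is hyperthick. Conversely, choosing the $g_n$ one at a time shows that every hyperthick set contains a set of this form.

\begin{lemma}\label{basic}
\leavevmode
\begin{enumerate}
 \item Images and preimages of hyperthick sets under surjective homomorphisms are hyperthick.
 \item If $P$ is (symmetrically) hyperthick and $p,q\in P$, then so is
 \[ P_{p,q}=\{s\in S: ps\in P\text{ and }qs\in P\}. \]
 \item If $I$ is a right ideal, then $\{1\}\cup I$ is hyperthick.
 \item A hyperthick set meets every two-sided ideal.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), lift or project $A$, $F$ and $g$. For (2), apply the definition to $pA\cup qA$. For (3), take any $g\in I$. For (4), take $A=\{1\}$ and $F=\{f\}$ with $f$ in the ideal.
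\end{proof}

\begin{theorem}\label{traps}
The following conditions are equivalent for a set $D\subseteq S$.
\begin{enumerate}
 \item $D$ contains a hyperthick set.
 \item For every $\varepsilon>0$ there is a fully supported measure of finite entropy with $\Prob(w_t\in D\text{ for all }t\ge0)\ge1-\varepsilon$.
 \item There is a non-degenerate measure with $\Prob(w_t\in D\text{ for all }t\ge0)>0$.
\end{enumerate}
For groups, the same holds with symmetrically hyperthick sets and symmetric measures.
\end{theorem}

\begin{proof}
Assume (1), and let $P\subseteq D$ be hyperthick. In Section~\ref{recordsec} take $r$ with $6/r\le\varepsilon$, and choose $g_n$ so that
\[
 (P\cap Q_n)\,g_n\,Q_n\subseteq P .
\]
In the symmetric case require this of $g_n^{-1}$ too. By Lemma~\ref{records}, all indices are good with probability at least $1-\varepsilon$. If $k$ is good and $w_{\tau_k-1}\in P$, then $w_t\in P$ for $\tau_k\le t<\tau_{k+1}$. Since $w_0\in P$, induction gives (2). Clearly (2) implies (3).

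Assume (3). For a finite set $A\subseteq S$ and $s\in S$, put
\[
 u_A(s)=\Prob(Asw_t\subseteq D\text{ for all }t\ge0).
\]
Call $A$ \emph{safe} if $u_A(1)>0$. Safe sets are contained in $D$, and $\{1\}$ is safe. We claim that for $A$ safe and $F$ finite there is $g$ such that $A\cup AgF$ is safe. Given the claim, the recursion \eqref{recursion} produces a hyperthick subset of $D$.

Let $E$ be the event that $Aw_t\subseteq D$ for all $t$. By the Markov property,
\[
 \Prob(E\mid\xi_1,\dots,\xi_t)\le u_A(w_t).
\]
L\'evy's zero-one law therefore gives $u_A(w_t)\to1$ almost surely on $E$. Moreover, considering only the paths with $w_k=f$, we get
\[
 1-u_A(s)\ge\mu^k(f)\,\big(1-u_A(sf)\big).
\]
Since $\mu$ is non-degenerate, we conclude that
\begin{equation}\label{levy}
 u_A(w_tf)\to1\quad\text{for all }f\in S,\text{ almost surely on }E .
\end{equation}
As $\Prob(E)>0$, there is $g\in S$ with
\begin{equation}\label{small}
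 \sum_{f\in F}\big(1-u_A(gf)\big)<\tfrac12\,u_A(1).
\end{equation}
By the union bound, $A\cup AgF$ is safe.

If $\mu$ is symmetric, we need \eqref{small} for both $g$ and $g^{-1}$. By \eqref{levy} there is $v$ with $u_A(v)>1/2$. Apply \eqref{levy} to the safe set $Av$ and the elements $v^{-1}f$. It shows that for large $t$ the random element $g=vw_tv^{-1}$ satisfies \eqref{small} with probability greater than $1/2$. Its inverse has the same law. So for some value of $g$ both $g$ and $g^{-1}$ satisfy \eqref{small}, and $A\cup AgF\cup Ag^{-1}F$ is safe. Iterating gives a symmetrically hyperthick subset of $D$.
\end{proof}

\subsection{Choquet--Deny actions}\label{actionsec}

\begin{theorem}\label{actions}
An action of $S$ on $X$ is Choquet--Deny if and only if
\[
 xP\cap yP\neq\varnothing\qquad\text{for all }x,y\in X\text{ and all hyperthick }P\subseteq S .
\]
If it is not Choquet--Deny, then some fully supported measure of finite entropy is not Liouville on $X$.

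If $S$ is a group, every symmetric non-degenerate measure is Liouville on $X$ if and only if the condition holds for all symmetrically hyperthick $P$.
\end{theorem}

\begin{proof}
Suppose that $xP\cap yP=\varnothing$. By Theorem~\ref{traps} there is a fully supported measure of finite entropy whose walk stays in $P$ with probability at least $2/3$. The function
\[
 h(z)=\Prob(zw_t\in xP\text{ for all large }t)
\]
is bounded and harmonic, and $h(x)\ge2/3$ while $h(y)\le1/3$.

Conversely, let $h$ be bounded and harmonic for a non-degenerate measure, with $h(x)>h(y)$. By Lemma~\ref{limits} there is a rational $c$ such that $\hat h(x)>c>\hat h(y)$ with positive probability. Hence there are $t_0\ge0$ and $v\in S$ such that, with positive probability,
\[
 w_{t_0}=v\qquad\text{and}\qquad h(xw_t)>c>h(yw_t)\quad\text{for all }t\ge t_0 .
\]
By the Markov property, the set $D=\{s:h(xvs)>c>h(yvs)\}$ satisfies condition (3) of Theorem~\ref{traps}. So it contains a hyperthick set $P$, and $xvP\cap yvP=\varnothing$.

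The symmetric case follows in the same way from the symmetric version of Theorem~\ref{traps}.
\end{proof}

By Lemma~\ref{basic}(1), it follows that quotients of Choquet--Deny monoids are Choquet--Deny. Another consequence is a strengthening of Ore's condition.

\begin{definition}
A monoid is \emph{hyperreversible} if every hyperthick set meets every right ideal.
\end{definition}

Explicitly, for every $a\in S$ and every sequence $(g_n)$, one of the products \eqref{products} must lie in $aS$.

\begin{lemma}\label{reversible}
Choquet--Deny monoids are hyperreversible, and hyperreversible monoids are left reversible.
\end{lemma}

\begin{proof}
In a Choquet--Deny monoid every hyperthick $P$ meets $aP\subseteq aS$, by Theorem~\ref{actions}. In a hyperreversible monoid $\{1\}\cup xS$ meets $yS$, by Lemma~\ref{basic}(3). If $1\in yS$ then $yS=S$, so in any case $xS$ meets $yS$.
\end{proof}

\subsection{Cancellativity and groups of fractions}\label{cancelsec}

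Sorenson conjectured that a right cancellative, left amenable semigroup is left cancellative. Klawe~\cite{klawe} found counterexamples. The statement becomes true if amenability is witnessed by a random walk of finite entropy. The proof adapts the entropy criterion of Kaimanovich and Vershik~\cite{kv} and Derriennic~\cite{derriennic}. We write $\Ent$ for Shannon entropy.

\begin{proposition}\label{entropy}
Let $T$ be a right cancellative monoid. If some non-degenerate measure $\mu$ of finite entropy is Liouville on $T$, then $T$ is left cancellative.
\end{proposition}

\begin{proof}
The measure $\sum_{k\ge0}2^{-k-1}\mu^k$ has finite entropy and full support. If $\Pi$ is the Markov operator of $\mu$, its Markov operator is $(2-\Pi)^{-1}$, which has the same fixed points. So we may assume that $\mu$ has full support.

Consider the mutual information
\[
 I_t=\Ent(\xi_1)-\Ent(\xi_1\mid w_{t+1})=\Ent(w_{t+1})-\Ent(w_{t+1}\mid\xi_1).
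\]
Given $\xi_1=s$, the element $w_{t+1}$ has the law of $sw_t$. By Lemma~\ref{merge}, $\Prob(\xi_1=s\mid w_{t+1})\to\mu(s)$ in $L^1$ for each $s$. Fatou's lemma gives $\liminf_t\Ent(\xi_1\mid w_{t+1})\ge\Ent(\xi_1)$, and so $I_t\to0$.

Right multiplications are injective, so
\[
 \Ent(w_{t+1})\ge\Ent(w_t\xi_{t+1}\mid\xi_{t+1})=\Ent(w_t).
\]
Therefore, for every $a\in T$,
\[
 I_t\ge\sum_s\mu(s)\big(\Ent(w_t)-\Ent(sw_t)\big)\ge\mu(a)\,\Ent(w_t\mid aw_t).
\]
Let $t\ge1$ and $v=\xi_2\cdots\xi_t$. The element $aw_t$ is a function of the pair $(a\xi_1,v)$. Using right cancellativity and then independence,
\[
 \Ent(w_t\mid aw_t)\ge\Ent(\xi_1v\mid a\xi_1,v)=\Ent(\xi_1\mid a\xi_1,v)=\Ent(\xi_1\mid a\xi_1).
\]
Letting $t\to\infty$ we find $\Ent(\xi_1\mid a\xi_1)=0$. Since $\mu$ has full support, left multiplication by $a$ is injective.
\end{proof}

To pass from a monoid to its group of fractions we need a one-sided form of Neumann's lemma.

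\begin{lemma}\label{cosets}
Let $T$ be a left reversible submonoid generating a group $G$. Then $T$ is not contained in a finite union of right cosets of subgroups of infinite index.
\end{lemma}

\begin{proof}
Suppose that $T\subseteq H_1c_1\cup\dots\cup H_kc_k$. Exhaust $G$ by increasing finite sets $K_n$, and use \eqref{ore} to choose $u_n$ with $K_nu_n\subseteq T$. Then $K_n\subseteq\bigcup_iH_ic_iu_n^{-1}$. After passing to a subsequence, for each $i$ the cosets $H_ic_iu_n^{-1}$ are either all equal or pairwise disjoint. Each element of $G$ lies in $K_n$ for all large $n$, so it lies in one of the constant cosets. By Neumann's lemma some $H_i$ has finite index.
\end{proof}

The first half of the next proof is essentially Jaworski's theorem~\cite[Theorem~4.8]{jaworski}. The second half uses the idea of switching elements from~\cite{fhtv}.

\begin{proposition}\label{cancellative}
A cancellative monoid $T$ is Choquet--Deny if and only if it embeds in an FC-hypercentral group.
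\end{proposition}

\begin{proof}
Let $T$ generate an FC-hypercentral group $G$. If $xT\cap yT$ were empty for some $x,y\in T$, the $2^n$ positive words of length $n$ in $x,y$ would be distinct. This is impossible, since $\langle x,y\rangle$ is virtually nilpotent and so has polynomial growth. Thus $T$ is left reversible, and \eqref{ore} holds.

Fix a non-degenerate measure on $T$, and let $T$ act on $G$ by right multiplication. Let $N$ be the set of $k\in G$ such that $h(kx)=h(x)$ for all $x\in G$ and all bounded harmonic $h$. Left translates of harmonic functions are harmonic, so $N$ is a normal subgroup. Suppose that $N\ne G$. Since $G/N$ is not ICC, there are $k\notin N$ and a finite set $K$ such that all conjugates of $k$ lie in $NK$. Choose $u\in T$ with $Ku\subseteq T$. For every $x\in G$ we have $kxw_tu\in Nxw_tKu$, and hence
\[
 h(kxw_tu)\in\{h(xw_ts):s\in Ku\}.
\]
Lemma~\ref{limits} gives $\hat h(kx)=\hat h(x)$ almost surely, so $h(kx)=h(x)$. This says that $k\in N$, a contradiction. So $N=G$, and the action of $T$ on $G$ is Choquet--Deny. The condition of Theorem~\ref{actions} passes to invariant subsets, so $T$ is Choquet--Deny.

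Conversely, let $T$ be cancellative and Choquet--Deny. It is left reversible by Lemma~\ref{reversible}, so it embeds in a group $G$ which it generates. Suppose that $G$ has an ICC quotient. Replacing $T$ by its image there, we may assume that $G$ is ICC. Pick $x\in T\setminus\{1\}$. We construct sets $P_n\subseteq T$ as in \eqref{recursion} with $xP_n\cap P_n=\varnothing$.

This holds for $P_0$. Given $P_{n-1}$, we need an element $g=g_n\in T$ which satisfies none of the finitely many equations
\[
 xagf=a'gf',\qquad xagf=a',\qquad xa=a'gf\qquad(a,a'\in P_{n-1},\ f,f'\in F_n).
\]
The first reads $g^{-1}kg=f'f^{-1}$, where $k=a'^{-1}xa\ne1$ by induction. Its solutions lie in one right coset of the centralizer of $k$, which has infinite index. Each of the other equations has a single solution, which is a coset of the trivial subgroup of the infinite group $G$. By Lemma~\ref{cosets} a suitable $g$ exists. The union $P$ of the $P_n$ is hyperthick and disjoint from $xP$, contradicting Theorem~\ref{actions}.
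\end{proof}

\subsection{Main statement}\label{mainsec}

\begin{theorem}[classification of Choquet--Deny monoids]\label{main}
A countable monoid $S$ is Choquet--Deny if and only if
\begin{itemize}
 \item $S$ is hyperreversible, and
 \item its largest right cancellative quotient $S/{\sim}$ embeds in an FC-hypercentral group.
\end{itemize}
If $S$ is finitely generated, one can replace ``FC-hypercentral'' by ``virtually nilpotent''. If either condition fails, there is a fully supported measure of finite entropy with a non-constant bounded harmonic function.
\end{theorem}

For two large classes the criterion simplifies.

\begin{corollary}\label{rightcanc}
A countable right cancellative monoid is Choquet--Deny if and only if it embeds in an FC-hypercentral group.
\end{corollary}

\begin{corollary}\label{linear}
A countable monoid of $d\times d$ matrices over a field is Choquet--Deny if and only if its elements of minimal rank all have the same image $V$, and the restrictions of its elements to $V$ generate an FC-hypercentral subgroup of $\mathrm{GL}(V)$.
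\end{corollary}

The two conditions of the theorem correspond to two stages in bringing a pair of points together. The condition on the group lets us make them equivalent modulo $\sim$. Hyperreversibility then lets us make them equal.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $S$ be Choquet--Deny. It is hyperreversible and left reversible by Lemma~\ref{reversible}. The quotient $S/{\sim}$ is Choquet--Deny and right cancellative. Like every countable monoid, it carries a fully supported measure of finite entropy. So it is cancellative by Proposition~\ref{entropy}, and embeds in an FC-hypercentral group by Proposition~\ref{cancellative}.

Conversely, assume the two conditions. Let $x,y\in S$ and let $P$ be hyperthick. The image of $P$ in $S/{\sim}$ is hyperthick, and $S/{\sim}$ is Choquet--Deny by Proposition~\ref{cancellative}. By Theorem~\ref{actions} there are $p,q\in P$ with $xp\sim yq$. Then $\{s:xps=yqs\}$ is a right ideal, so it contains an element $s$ of the hyperthick set $P_{p,q}$. Now $xps=yqs$ lies in $xP\cap yP$, and $S$ is Choquet--Deny by Theorem~\ref{actions}.

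The last two assertions follow from Section~\ref{algebra} and Theorem~\ref{actions}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rightcanc}]
Combine Propositions~\ref{entropy} and~\ref{cancellative}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{linear}]
The elements of minimal rank form a two-sided ideal $J$. If $S$ is left reversible and $j,j'\in J$, then $js=j's'$ for some $s,s'$. By minimality of the rank, this product has the same image as $j$ and as $j'$. So for both implications we may assume that the elements of $J$ have a common image $V$.

Fix $j\in J$. For $s\in S$, the space $sV$ is the image of $sj\in J$, so $sV=V$. Hence $xs=ys$ implies that $x$ and $y$ agree on $V$, which in turn implies $xj=yj$. If $S$ is Choquet--Deny, the monoid $S|_V$ of restrictions is therefore $S/{\sim}$, and Theorem~\ref{main} applies. (The group generated by a left reversible monoid is its group of fractions, so it does not depend on the embedding.)

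Conversely, if $S|_V$ generates an FC-hypercentral group, it is Choquet--Deny. Given $x,y\in S$ and a hyperthick $P$, we find $p,q\in P$ such that $xp$ and $yq$ agree on $V$. Choose $g$ with $\{p,q\}gj\subseteq P$. Then $xpgj=yqgj\in xP\cap yP$.
\end{proof}

\begin{example}
Following Mal'cev~\cite{malcev}, for $x,y,z_1,z_2,\ldots\in S$ define
\[
 X_0=x,\quad Y_0=y,\qquad X_n=X_{n-1}z_nY_{n-1},\quad Y_n=Y_{n-1}z_nX_{n-1}.
\]
Suppose that for every choice of these elements there is $n$ with $X_n=Y_n$. This covers all monoids which are nilpotent in Mal'cev's sense. Then $S$ is Choquet--Deny. Indeed, let $P$ be hyperthick. If $X_{n-1}=xp$ and $Y_{n-1}=yq$ with $p,q\in P$, choose $z_n$ with $\{p,q\}z_n\{X_{n-1},Y_{n-1}\}\subseteq P$. In this way $X_n\in xP$ and $Y_n\in yP$ for all $n$, so the two sets meet.
\end{example}

The next two examples show that neither condition of Theorem~\ref{main} can be dropped, even when all groups involved are cyclic.

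\begin{example}\label{bicyclic}
The bicyclic monoid $B=\langle a,b\mid ab=1\rangle$ consists of the elements $b^ia^j$, and has quadratic growth. It is left reversible, and $b^ia^j\mapsto j-i$ identifies $B/{\sim}$ with $\Z$. The set $\{a^j:j\ge0\}$ is hyperthick, as one sees by taking for $g$ a high power of $a$. It misses $bB$, so $B$ is not Choquet--Deny.
\end{example}

\begin{example}
Let $S$ be the monoid, under composition, of the maps $z\mapsto2^nz+u$ of $U=\Z[\frac12]/\Z$, where $n\ge0$ and $u\in U$. This is a semidirect product of the kind used in~\cite{klawe}. Each right ideal consists of all maps with $n\ge n_0$, for some $n_0$. It is therefore two-sided, and $S$ is hyperreversible by Lemma~\ref{basic}(4). All the maps are surjective, so $S$ is right cancellative. But $2^n(z+u)=2^nz$ for large $n$. So $S$ is not left cancellative, and every homomorphism from $S$ to a group lands in a cyclic subgroup. By Corollary~\ref{rightcanc}, $S$ is not Choquet--Deny.
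\end{example}

\section{Flows and Schreier graphs}\label{applications}

\subsection{Proximal flows as boundaries}

A \emph{flow} is a nonempty compact Hausdorff space $Y$ with a left action of $S$ by continuous maps. It is \emph{minimal} if every orbit is dense, and \emph{proximal} if every orbit closure in $Y\times Y$ meets the diagonal. The monoid is \emph{strongly amenable} if every proximal flow has a fixed point (see~\cite{glasner} for groups).

A probability measure $\nu$ on a metrizable flow is a \emph{$\mu$-boundary}~\cite{furstenberg} if $\nu=\sum_s\mu(s)\,s\nu$ and $w_t\nu$ converges almost surely to a point mass. If $\mu$ is non-degenerate, then $s\nu\le C_s\nu$ for suitable constants $C_s$. In particular, $\supp\nu$ is invariant.

Boundaries arise from convergent walks. Suppose that $w_ty$ converges almost surely to a point $z$ with law $\nu$. Then $w_t\nu$ is the conditional law of $z$ given the first $t$ steps. So $\nu$ is stationary, and it is a $\mu$-boundary by martingale convergence.

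\begin{definition}
A point $y$ of a flow is \emph{attracting} if for every neighborhood $V$ of $y$ and every finite $F\subseteq S$ there is $g\in S$ with $gFy\subseteq V$.
\end{definition}

\begin{lemma}\label{proximal}
Every point of a minimal proximal flow is attracting.
\end{lemma}

\begin{proof}
Every orbit closure in $Y^k$ meets the diagonal. Indeed, by induction and compactness it contains a point $(z,\dots,z,z')$, and we can apply proximality to $(z,z')$. By minimality it then contains the whole diagonal. Apply this to the tuple $(fy)_{f\in F}$.
\end{proof}

The use of records to force convergence in the next proof is close to their use for lamp configurations in~\cite[Section~2]{cf}.

\begin{theorem}\label{boundaries}
A subset of a metrizable flow is the support of a $\mu$-boundary, for some non-degenerate $\mu$, if and only if it is the orbit closure of an attracting point. One can take $\mu$ fully supported and of finite entropy. In particular, every metrizable minimal proximal flow is the support of such a boundary.
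\end{theorem}

\begin{proof}
Fix a compatible metric $d$, and let $y$ be attracting. In Section~\ref{recordsec} choose $g_n$ so that
\[
 d(ag_nfy,\,ay)<2^{-n}\qquad\text{for all }a,f\in Q_n .
\]
This is possible because the finitely many maps $a$ are continuous at $y$. If $k$ is good, then $d(w_ty,w_{\tau_k-1}y)<2^{-n_k}$ for $\tau_k\le t<\tau_{k+1}$. By Lemma~\ref{records}, almost surely all but finitely many indices are good, so $w_ty$ converges to some $z\in\overline{Sy}$. Its law $\nu$ is a $\mu$-boundary. For each $m\ge r$, with positive probability $n_1=m$ and all indices are good, in which case $d(z,y)\le2^{1-m}$. So $y\in\supp\nu$, and $\supp\nu=\overline{Sy}$ by invariance.

Conversely, let $\nu$ be a $\mu$-boundary, say $w_t\nu\to\delta_z$. Then $z$ has law $\nu$. Let $V$ be open with $\nu(V)>0$, and let $F$ be finite. On the event $z\in V$ we have $w_t\nu(V)\to1$. Since $f\nu\le C_f\nu$, also $w_tf\nu(V)\to1$ for each $f\in F$. So for every $\varepsilon>0$ there is $g$ with $\nu\{y:gFy\subseteq V\}>1-\varepsilon$. Hence for $\nu$-almost every $y$ there is $g$ with $gFy\subseteq V$. Letting $V$ range over a countable base and $F$ over the finite sets, we see that almost every $y\in\supp\nu$ is attracting and has orbit closure $\supp\nu$.

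The last assertion follows from Lemma~\ref{proximal}.
\end{proof}

\begin{corollary}\label{strong}
A monoid is Choquet--Deny if and only if every attracting point of every flow is fixed. In particular, Choquet--Deny monoids are strongly amenable.
\end{corollary}

\begin{proof}
Let $y$ be attracting with $sy\ne y$, and choose an open $V\ni y$ with $sV\cap V=\varnothing$. The set $P=\{p:py\in V\}$ is hyperthick, because $\bigcap_{a\in A}a^{-1}V$ is a neighborhood of $y$ for every finite $A\subseteq P$. Since $sP\cap P=\varnothing$, the monoid is not Choquet--Deny.

Conversely, let $h:S\to[0,1]$ be harmonic for a non-degenerate measure. View $h$ as a point of the flow $[0,1]^S$ with action $(s\eta)(x)=\eta(xs)$, whose fixed points are the constant functions. By Lemma~\ref{limits}, $w_th\to\hat h$ almost surely, so the law of $\hat h$ is a $\mu$-boundary. If all attracting points are fixed, Theorem~\ref{boundaries} shows that this law is concentrated on one constant function. Then $h=\E\hat h$ is constant.

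Finally, a proximal flow contains a minimal one, to which Lemma~\ref{proximal} applies.
\end{proof}

\begin{example}
The bicyclic monoid of Example~\ref{bicyclic} is strongly amenable, although it is not Choquet--Deny. Indeed, in any flow $Y$ the set $\bigcap_nb^nY$ is nonempty and compact, and $b$ maps it onto itself. Since $ab=1$, the elements $a$ and $b$ act on it as mutually inverse homeomorphisms. If $Y$ is proximal, this is a proximal flow of $\Z$, so it has a fixed point.
\end{example}

\subsection{Schreier graphs of the lamplighter group}\label{lampsec}

Finitely generated Choquet--Deny groups have polynomial growth, and for groups the property can be tested on symmetric measures~\cite{fhtv}. We now show that both facts fail for Schreier graphs.

Let $L$ be the group of finitely supported functions $\Z\to\F_2$. The lamplighter group is $G=L\rtimes\Z$, with product
\[
 (u,m)(u',m')=\big(u+u'(\cdot-m),\,m+m'\big).
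\]
For a subgroup $H\le L$ we identify $H\backslash G$ with $(L/H)\times\Z$, and call the second coordinate the \emph{position}. Write $\langle\chi,u\rangle=\sum_j\chi(j)u(j)$, and let $H^\perp\subseteq\F_2^{\Z}$ be the annihilator of $H$. A subset of $\Z$ is \emph{syndetic} if it meets every interval of some fixed length.

\begin{proposition}\label{lamps}
For $H\le L$, the action on $H\backslash G$ is Choquet--Deny if and only if every nonzero element of $H^\perp$ has syndetic support.
\end{proposition}

\begin{proof}
Let $\chi\in H^\perp$ be nonzero and vanish on arbitrarily long intervals. The set $P=\{(u,m):\langle\chi,u\rangle=0\}$ is hyperthick. Indeed, given $A$ and $F$, choose $g=(0,k)$ so that in every product $agf$ the lamps switched by $f$ lie in an interval where $\chi$ vanishes. Pick $u_0$ with $\langle\chi,u_0\rangle=1$, and let $x,y$ be the cosets of $1$ and $(u_0,0)$. The function $\langle\chi,\cdot\rangle$ is well defined on $H\backslash G$. It equals $0$ on $xP$ and $1$ on $yP$, so the action is not Choquet--Deny.

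Now suppose that all supports are syndetic. Let $P$ be hyperthick, and let $x,y$ have positions $m,m'$. There is $g$ such that $p=g$ and $q=g\,(0,m-m')$ lie in $P$. Replacing $x,y,P$ by $xp,yq,P_{p,q}$, we may assume that $x$ and $y$ have the same position. They then differ by some $v\in L/H$.

Let $L_n\le L$ consist of the functions supported in $[-n,n]$. Choose $g_1,g_2,\dots$ successively so that $B_n=g_1L_1\cdots g_nL_n\subseteq P$. All points of $xB_n$ have the same position $m_n$. Their first coordinates form a coset of the subspace $V_n\le L/H$ spanned by the lamps at the sites of
\[
 Z_n=\bigcup_{i\le n}[m_i-i,\,m_i+i].
\]
The set $yB_n$ is the translate of $xB_n$ by $v$. The union of the $Z_n$ meets every syndetic set, so no nonzero element of $H^\perp$ vanishes on it. Hence $\bigcup_nV_n=L/H$. For large $n$ we have $v\in V_n$, so $xB_n=yB_n$, and Theorem~\ref{actions} applies.
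\end{proof}

\begin{example}\label{growth}
Enumerate $\Z$ as $z_1,z_2,\dots$, and let $C_k$ be the set of integers which lie in $z_k+4^k\Z$ and in no $z_i+4^i\Z$ with $i<k$. The nonempty $C_k$ partition $\Z$ into periodic classes. An interval of $R$ integers contains at most $4^{-k}R+1$ points of $C_k$, so it meets at least $2R/3$ classes.

Let $H$ consist of the $u\in L$ whose sum over each class is zero. The elements of $H^\perp$ are constant on each class, so $H\backslash G$ is Choquet--Deny. With the standard generators, one reaches at least $2^{2R/3}$ points in at most $2R$ steps. So this Schreier graph has exponential growth, and yet every non-degenerate random walk on it is Liouville.
\end{example}

\begin{example}
Let $H=\{u\in L:\sum_{j\ge0}u(j)=0\}$, so that $H\backslash G=\F_2\times\Z$. This action is not Choquet--Deny, since $\N$ is not syndetic. However, every symmetric non-degenerate measure is Liouville on it.

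To see this, let $P$ be symmetrically hyperthick. As above, it suffices to treat distinct points $x,y$ with the same position $m$. Let $e\in L$ be the lamp at $|m|$, and choose $g$ with $g^{\pm1}\{1,e\}\subseteq P$. After inverting $g$ if necessary, its position is nonnegative. Then $xg=yge$.
\end{example}

\appendix

\section{The Choquet--Deny property as a well-foundedness condition}\label{complexity}

Through \eqref{products}, the criterion of Theorem~\ref{actions} quantifies over all infinite sequences in $S$. We show here that such a quantifier is unavoidable, even for transitive actions of one finitely generated metabelian group. By contrast, a finitely generated group has only countably many normal subgroups with Choquet--Deny quotient, since these quotients are virtually nilpotent and hence finitely presented.

We keep the notation of Section~\ref{lampsec}, and view the subgroups of $L$ as a closed subset of $\{0,1\}^L$. A \emph{tree} is a subset of $\N^{<\N}$ closed under initial segments. It is \emph{well-founded} if it has no infinite branch. The well-founded trees form a complete coanalytic set~\cite[Section~27.A]{kechris}.

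\begin{theorem}
The set of subgroups $H\le L$ for which $H\backslash G$ is Choquet--Deny is complete coanalytic. In particular, it is not Borel.
\end{theorem}

\begin{proof}
The set is coanalytic by Proposition~\ref{lamps}. We construct a continuous reduction from the well-founded trees.

Example~\ref{growth} partitions $\Z$ into infinitely many periodic classes. Relabel them as $A_\sigma$ for $\sigma\in\N^{<\N}$, with $0\in A_\varnothing$. For every $R\ge0$ and $\rho\in\N^{<\N}$, choose an interval $I_{R,\rho}=[k,k+R]$ such that $k+i$ and $i$ lie in the same class for $0\le i\le R$. By periodicity there are infinitely many choices each time, so we can make all these intervals disjoint. For $j\in\Z$ fix $\beta_j\in\N^\N$, in such a way that $\beta_j$ extends $\rho$ whenever $j\in I_{R,\rho}$. Sequences are indexed from $0$.

Given a tree $\mathcal T$, let $W$ be the $\F_2$-vector space with basis $(e_\sigma)_{\sigma\in\mathcal T}$, and put $e_\sigma=0$ for $\sigma\notin\mathcal T$. Define
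\[
 q_j=e_\sigma+e_{\sigma^\frown\beta_j(|\sigma|)}\quad(j\in A_\sigma),\qquad
 H_{\mathcal T}=\Big\{u\in L:\sum_ju(j)\,q_j=0\Big\}.
\]
Whether a given $u$ lies in $H_{\mathcal T}$ depends on finitely many nodes, so the map $\mathcal T\mapsto H_{\mathcal T}$ is continuous. The elements of $H_{\mathcal T}^\perp$ are the sequences $\chi(j)=\lambda(q_j)$, where $\lambda$ is a linear functional on $W$.

Suppose that $\mathcal T$ is well-founded and $\lambda\neq0$. There is a node $\sigma$ with $\lambda(e_\sigma)=1$ and $\lambda(e_{\sigma^\frown i})=0$ for all $i$, since otherwise we could build an infinite branch. Then $\chi=1$ on the syndetic set $A_\sigma$. By Proposition~\ref{lamps} the action is Choquet--Deny.

Suppose instead that $\mathcal T$ has an infinite branch $\gamma$. Let $\lambda(e_\sigma)=1$ exactly when $\sigma$ is an initial segment of $\gamma$. For $j\in A_\sigma$, we have $\chi(j)=1$ exactly when $\sigma$ is an initial segment of $\gamma$ and $\beta_j(|\sigma|)\ne\gamma(|\sigma|)$. If $\rho(0)\ne\gamma(0)$, then $\chi=1$ on $I_{0,\rho}$, so $\chi$ is nonzero. Given $R$, let $\rho$ be an initial segment of $\gamma$ longer than every $\sigma$ for which $A_\sigma$ meets $[0,R]$. Then $\chi$ vanishes on $I_{R,\rho}$. So the support of $\chi$ is not syndetic, and the action is not Choquet--Deny.
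\end{proof}

\end{document}
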